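\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\vv}{\mathsf v}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Uniqueness of Maximal Ellipsoids\\ for Log-Concave Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Several classical problems ask for an ellipsoid that captures as much of a
measure as its volume allows. They include the minimum volume ellipsoid, S- and
minimum covariance determinant functionals of robust statistics, and the maximal
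intersection position of convex geometry. These problems are not convex, and the
known uniqueness results require symmetry. We prove uniqueness for every
log-concave measure, apart from two trivial situations, together with a stability
estimate. The main step shows that the logarithm of the captured mass, maximized
over the center, is geodesically concave in the shape matrix. This is a strong
(B)-theorem without symmetry. It is obtained by bounding the second variation
with a weighted Poincar\'e inequality. As applications, every convex body has a unique maximal intersection
ellipsoid of each volume between those of its John and L\"owner ellipsoids, and
the population version of the C-step iteration for the minimum covariance
determinant reaches the global optimum from every starting point.
\end{abstract}

\section{Introduction}

Let $P(dx)=f(x)\,dx$ be a probability measure on $\R^d$ and let
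$G:\R^d\to[0,1]$ be a radial function, which we call the \emph{window}. A center
$z\in\R^d$ and a positive definite matrix $\Sigma$ capture the mass
\[
 M(z,\Sigma)=\int G\big(\Sigma^{-1/2}(x-z)\big)\,P(dx).
\]
The \emph{maximal ellipsoid problem} at log-volume $v\in\R$ is
\begin{equation}\label{ME}
 m(v)=\max\big\{M(z,\Sigma):\ \tfrac12\log\det\Sigma=v\big\}. \tag{ME}
\end{equation}
If $G$ is the indicator of the unit ball, this asks for the most probable
ellipsoid of a given volume. Neither $M$ nor $\log M$ is concave in $(z,\Sigma)$
in general, and a multimodal $P$ can have several solutions. We show that
log-concavity of $P$ is enough for uniqueness. We know of no earlier result of
this kind in dimension $d\ge2$ that does not assume some symmetry of $P$.

In robust statistics, \eqref{ME} defines the minimum volume ellipsoid (MVE)
\cite{Rou} and the S-functionals of location and scatter \cite{Dav,Lop}. It also
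governs the minimum covariance determinant (MCD) \cite{Rou}. The asymptotic theory
of the corresponding estimators starts from uniqueness of the population solution.
This was proved for unimodal elliptical laws in \cite{Dav,BDJ}. Tatsuoka and Tyler
\cite{TT} extended it, for S-functionals including the MVE, to a larger class of
symmetric laws. For general laws, the consistency and central limit theorems of
Cator and Lopuha\"a \cite{CL} for the MCD take uniqueness as a hypothesis.

In convex geometry, $P$ is uniform on a convex body $K$, and the solutions of
\eqref{ME} interpolate between the John and L\"owner ellipsoids. Artstein-Avidan
and Katzin \cite{AK} introduced this \emph{maximal intersection position} for
symmetric bodies and related its uniqueness to the (B)-conjecture. Non-symmetric
bodies are considered in \cite{AP}, and a Gaussian analogue appears in \cite{Bob}.
The strong (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM} says
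that $t\mapsto\mu(e^{tD}K)$ is log-concave when $\mu$ is standard Gaussian, $D$ is
diagonal and $K=-K$. Recent work on the Gaussian case includes sharp stability for
even measures \cite{Put} and a version with different covariance matrices
\cite{MNT}. The result closest to ours is due to Cordero-Erausquin and Rotem
\cite{CR}, who extended the strong (B)-theorem for symmetric $K$ to a large class
of rotationally invariant $\mu$. Symmetry cannot simply be dropped from these
statements \cite{NT}. We replace it by optimization over the center.

\paragraph{Methodology}
Sheng, Wu, Gonz\'alez-Sanz and Nutz \cite{SWGN} study mean-field variational
inference by writing each candidate measure as the image of a fixed base measure
under a transport map; see also \cite{JCP}. Their non-convex problem becomes convex
in the map, and stability follows from its first and second variations. Problem
\eqref{ME} can be written in a similar form. By the Gibbs principle, $-\log M(z,\Sigma)$ is the minimum
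over transport maps $T$ of a functional that is jointly convex in $(T,z)$. When
$\Sigma$ varies as well, the second variation has exactly one term of indefinite
sign. We show that the curvature of the entropy in $T$ dominates this term whenever
the center is optimal.

The resulting computation is a form of the $L^2$ method of \cite{CFM,CR}, and as
there it leads to a weighted Poincar\'e inequality. The inequality of \cite{CR}
concerns odd functions and even measures. We need one for all functions and all
log-concave perturbations of the window. We obtain it by evaluating the second
variation at another base measure, in which the window is replaced by its tail
integral. For the ball this amounts to weighting Bochner's formula by $1-|x|^2$, a
device used by Xia and Xiong \cite{XX} for Steklov eigenvalues.

\paragraph{Results}
We treat windows that are nonincreasing and log-concave as functions of $|x|^2$.
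Theorem~\ref{th:concave} states that
\[
 \Phi(\Sigma)=\max_{z}\log M(z,\Sigma)
\]
is geodesically concave for every log-concave $P$, with an explicit curvature
bound. Theorem~\ref{th:unique} states that \eqref{ME} has a unique solution unless
the window can cover all of $P$ or can fit inside the region where $f$ is maximal.
It also bounds the distance of any $\Sigma$ to the optimal one by its loss in value.
Proposition~\ref{pr:stationary} shows that stationary points are global maximizers.

The concavity of $\Phi$ for even $f$ is contained in \cite{CR}, where more general
windows are allowed. We do not know whether our results extend to all of those
windows. For the Gaussian window, the underlying infinitesimal inequality is
implicit in \cite{CFM}, whose argument uses only that the measure is centered. The
statistical applications need compactly supported windows and general $f$, which
neither work covers.

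\paragraph{Organization}
Section~\ref{se:prelim} fixes notation. Section~\ref{se:main} contains the main
statements and the lifted problem, and Section~\ref{se:appl} the applications.
Concavity is proved in Section~\ref{se:concave}, and uniqueness and stability in
Section~\ref{se:unique}. Routine facts are collected in Section~\ref{se:tech}.

\subsection{Notation and Preliminaries}\label{se:prelim}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the Frobenius norm, and
$H(a,b)=a\cdot Hb$ for a matrix $H$. Throughout, $f=e^{-V}$ with
$V:\R^d\to\R\cup\{+\infty\}$ convex. Such a density satisfies $f(x)\le Ce^{-c|x|}$
for some $c,C>0$. The window is
\[
 G=e^{-W},\qquad W(x)=w(|x|^2/2),
\]
where $w:[0,\infty)\to[0,\infty]$ is convex, nondecreasing, finite near $0$ and not
identically zero, with $w(0)=0$. Examples are the indicator of the unit ball,
$(1-|x|^2)_+^p$ for $p>0$, and $e^{-|x|^2/2}$. We put $c_0=\|f\|_\infty\|G\|_1$.

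The pair $(V,w)$ is \emph{regular} if both functions are finite and smooth,
$\nabla^2V$ lies between two positive multiples of $I$, $w'>0$, and $w''$ vanishes
outside a bounded set. For regular pairs we do not require $\int f=1$.

Positive definite matrices form a complete Riemannian manifold with distance
\[
 \dist(\Sigma,\Sigma')=\tfrac12\big\|\log(\Sigma^{-1/2}\Sigma'\Sigma^{-1/2})\big\|.
\]
The geodesics through $\Sigma=AA^\top$ are the curves
\begin{equation}\label{eq:geo}
 \Sigma_t=Ae^{2tD}A^\top,\qquad D\text{ symmetric},
\end{equation}
with speed $\|D\|$. Any two points are joined by one. The log-volume
$\vv(\Sigma)=\frac12\log\det\Sigma$ is affine along geodesics, with slope $\tr D$.
Replacing $f(x)$ by $|\det A|f(z+Ax)$ moves $(z,AA^\top)$ to $(0,I)$. This
substitution preserves log-concavity, regularity and distances, and we use it
freely.

By Pr\'ekopa's theorem \cite{Pre}, $M(\cdot,\Sigma)$ is log-concave. We also need
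the equality case of the Pr\'ekopa--Leindler inequality.

\begin{theorem}[Dubuc \cite{Dub}]\label{th:dubuc}
Let $u_-,u_0,u_+\ge0$ have the same finite positive integral, and suppose that
$u_0(\frac{x+y}2)^2\ge u_-(x)u_+(y)$ for all $x,y\in\R^d$. Then there is $c\in\R^d$
with $u_-(x-c)=u_0(x)=u_+(x+c)$ for almost every $x$.
\end{theorem}

\section{Main Results}\label{se:main}

\subsection{Concavity of the Captured Mass}

\begin{theorem}\label{th:concave}
\textup{(i)} For every log-concave $P$ and every window $G$, the function $\Phi$ is
concave along all geodesics.

\textup{(ii)} If $(V,w)$ is regular, then $\Phi$ is smooth. Let $z$ maximize
$M(\cdot,AA^\top)$, let $\nu$ be the probability measure with density proportional
to $f(z+Ax)G(x)$, and put $S=\int w'(|x|^2/2)\,xx^\top\nu(dx)$. Then
$0\preceq S\preceq I$, and along \eqref{eq:geo},
\begin{equation}\label{eq:curv}
 \frac{d}{dt}\Big|_{t=0}\Phi(\Sigma_t)=\tr(SD),\qquad
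 \frac{d^2}{dt^2}\Big|_{t=0}\Phi(\Sigma_t)\le-\frac12\tr\big(D^2S(I-S)\big).
\end{equation}
\end{theorem}

The bound \eqref{eq:curv} controls the Hessian of $\Phi$ by its gradient, with no
other dependence on $f$, $G$ or $d$. This is what allows strict concavity to
survive when $f$ and $G$ are indicator functions.

\subsection{Uniqueness and Stability}

The maximum in \eqref{ME} is attained (Lemma~\ref{le:compact}), and clearly
$m(v)\le\min\{1,c_0e^v\}$. We have $m(v)=1$ exactly when some admissible window
equals one $P$-almost everywhere. We have $m(v)=c_0e^v$ exactly when some
admissible pair $(z,\Sigma)$ is \emph{flat}, meaning that $f=\|f\|_\infty$ almost
everywhere on the support of $G(\Sigma^{-1/2}(\cdot-z))$. Uniqueness can fail in
both cases, as very large or very small ellipsoids show when $P$ is uniform on a
cube. There are no other exceptions.

\begin{theorem}\label{th:unique}
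Let $P$ be log-concave. Then $\log m$ is concave. If $m(v)<\min\{1,c_0e^v\}$, then
\eqref{ME} has a unique solution $(z^*,\Sigma^*)$, and every supergradient $s$ of
$\log m$ at $v$ lies in $(0,1)$. Moreover, for every positive definite $\Sigma$,
\begin{equation}\label{eq:growth}
 \dist(\Sigma,\Sigma^*)\le\frac{2\Delta}{s(1-s)}+\sqrt{\frac{8\Delta}{s(1-s)}},
\end{equation}
where $\Delta=\log m(v)+s(\vv(\Sigma)-v)-\Phi(\Sigma)\ge0$.
\end{theorem}

When $\vv(\Sigma)=v$, the quantity $\Delta$ is the loss in log-mass caused by using
the shape $\Sigma$. The next result shows that the first-order conditions identify
the solution.

\begin{proposition}\label{pr:stationary}
Let $P$ be log-concave and $M(z,\Sigma)>0$. Suppose that $\nabla_zM(z,\Sigma)$
exists and vanishes, and that $t\mapsto M(z,\Sigma_t)$ has derivative zero at $t=0$
for every geodesic \eqref{eq:geo} with $\tr D=0$. Then $(z,\Sigma)$ solves
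\eqref{ME} for $v=\vv(\Sigma)$.
\end{proposition}

\subsection{The Lifted Problem}\label{se:lift}

Let $(V,w)$ be regular and let $H(\mu)=\int\mu\log\mu$. The Gibbs principle gives
\[
 -\log M(z,\Sigma)=\min_\mu\Big\{\int\big[V(x)+W(\Sigma^{-1/2}(x-z))\big]\mu(dx)
 +H(\mu)\Big\}.
\]
As in \cite{SWGN}, fix a base measure $\nu$ and write $\mu=T_\sharp\nu$, where $T$
is the gradient of a convex function. Up to the constant $H(\nu)$, the expression
in braces becomes
\[
 \mathcal F(T;z,\Sigma)=\int\big[V(T)+W(\Sigma^{-1/2}(T-z))-\log\det\nabla T\big]\,d\nu .
\]
This is the lifted functional of \cite{SWGN} without the product constraint, and
with $(z,\Sigma)$ as additional variables. It is jointly convex in $(T,z)$.

To study $M$ near $(0,I)$, we choose the base $\nu\propto e^{-V-W}$, so that the
optimal map is the identity. Write $\E$ for integration against $\nu$, and set
\[
 \omega(x)=w'(|x|^2/2),\qquad S=\E[\omega\,xx^\top].
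\]
Then $\nabla W=\omega x$, and the center $z=0$ is optimal exactly when
$\E[\omega x]=0$. Assume this, fix $b\in\R^d$ and a symmetric $D$, and put
$Y(x)=Dx+b$. For a gradient field $R$, the second derivative of
$\mathcal F(\mathrm{id}+tR;\,tb,e^{2tD})$ at $t=0$ is
\begin{equation}\label{eq:Q}
\begin{aligned}
 \mathcal Q(R)={}&\E\big[\|\nabla R\|^2+\nabla^2V(R,R)+\nabla^2W(R-Y,R-Y)\big]\\
 &+\tr(D^2S)-2\,\E[\omega\,Dx\cdot R].
\end{aligned}
\end{equation}
Lemma~\ref{le:second} shows that $\inf_R\mathcal Q(R)$ is the second derivative of
$-\log M$. Only the last term in \eqref{eq:Q} can be negative, and
Lemma~\ref{le:dual} controls it.

\section{Applications}\label{se:appl}

\subsection{Convex Bodies}

\begin{corollary}[Strong (B)-theorem without symmetry]
Let $\mu(dx)=G(x)\,dx$, for example Gaussian measure or Lebesgue measure on a ball.
For every convex body $K\subset\R^d$ and every symmetric matrix $D$, the function
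$t\mapsto\max_z\mu(e^{tD}K+z)$ is log-concave.
\end{corollary}

\begin{proof}
With $P$ uniform on $K$, this function equals
$\mathrm{vol}(K)\exp(t\tr D+\Phi(e^{-2tD}))$. Apply Theorem~\ref{th:concave}.
\end{proof}

\begin{corollary}[Maximal intersection position]
Let $K$ be a convex body, and let $a$ lie between the volumes of its John and
L\"owner ellipsoids. Exactly one ellipsoid $E$ of volume $a$ maximizes
$\mathrm{vol}(K\cap E)$.
\end{corollary}

\begin{proof}
Let $P$ be uniform on $K$ and let $G$ be the indicator of the unit ball. If $a$ is
strictly between the two volumes, no ellipsoid of volume $a$ contains $K$ or is
contained in $K$. Hence Theorem~\ref{th:unique} applies. At the endpoints, the claim
is the classical uniqueness of the John and L\"owner ellipsoids.
\end{proof}

\subsection{The Minimum Volume Ellipsoid and S-Functionals}

For $\gamma\in(0,1)$, the S-functional of $P$ solves
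\begin{equation}\label{S}
 \text{minimize }\det\Sigma\quad\text{subject to}\quad M(z,\Sigma)\ge\gamma. \tag{S}
\end{equation}
In the usual notation, the loss function is $1-G$. The indicator of the ball gives
the MVE, $(1-|x|^2)_+^3$ gives Tukey's biweight, and the Gaussian window gives the
Welsch loss. For any probability measure $\tilde P$, let
$\varepsilon(\tilde P)=\sup_E|\tilde P(E)-P(E)|$, where $E$ ranges over ellipsoids.

\begin{corollary}\label{co:S}
Let $P$ be log-concave, and assume that no flat pair has mass $\gamma$. Then
\eqref{S} has a unique solution $(z^*,\Sigma^*)$. There are $C,\varepsilon_0>0$,
depending on $P,G,\gamma$, such that every solution $(\tilde z,\tilde\Sigma)$ of
\eqref{S} for a measure $\tilde P$ with $\varepsilon(\tilde P)\le\varepsilon_0$
satisfies
\[
 \dist(\tilde\Sigma,\Sigma^*)\le C\sqrt{\varepsilon(\tilde P)}.
\]
Moreover, $\tilde z\to z^*$ as $\varepsilon(\tilde P)\to0$.
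\end{corollary}

\begin{proof}
The function $\log m$ is concave and has limits $-\infty$ and $0$ at $-\infty$ and
$+\infty$; see \eqref{eq:limits}. It is therefore strictly increasing where it is
negative. So $m(v_\gamma)=\gamma$ defines $v_\gamma$, and $v_\gamma$ is convex in
$\log\gamma$, hence locally Lipschitz in $\gamma$. The solutions of \eqref{S} are
those of \eqref{ME} at $v_\gamma$, and Theorem~\ref{th:unique} gives uniqueness.

Write $\varepsilon=\varepsilon(\tilde P)$. The level sets of a window are
ellipsoids, so the masses under $P$ and $\tilde P$ differ by at most $\varepsilon$.
Thus $M(\tilde z,\tilde\Sigma)\ge\gamma-\varepsilon$. Also, a solution for $P$ at
level $\gamma+\varepsilon$ is feasible for $\tilde P$ at level $\gamma$, so
$\vv(\tilde\Sigma)\le v_{\gamma+\varepsilon}$. In \eqref{eq:growth} we get
\[
 \Delta\le\log\frac{\gamma}{\gamma-\varepsilon}+s(v_{\gamma+\varepsilon}-v_\gamma)
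 =O(\varepsilon).
\]
Finally, $\tilde z$ stays bounded by Lemma~\ref{le:compact}. Each of its limit points
$z$ has $M(z,\Sigma^*)\ge\gamma$, and so equals $z^*$.
\end{proof}

The hypothesis holds for all $\gamma$ if $\{f=\|f\|_\infty\}$ is a null set. The
measure $\tilde P$ need not be log-concave. Since ellipsoids form a
Vapnik--Chervonenkis class, $\tilde P$ may be the empirical measure of an i.i.d.\
sample. Hence the MVE and S-estimators are strongly consistent under the hypothesis
of the corollary.

\subsection{The Minimum Covariance Determinant}

For a Borel set $B$ with $P(B)=\gamma\in(0,1)$, let $z(B)$ and $C(B)$ be the mean and
covariance of $P(\cdot\mid B)$. The MCD problem is to minimize $\det C(B)$ over such
sets. The standard algorithm iterates the \emph{C-step} of Rousseeuw and Van
Driessen \cite{RV}. Given $(z,C)$, take the ellipsoid
\[
 E=\{x:\ C^{-1}(x-z,x-z)\le r^2\}\quad\text{with }P(E)=\gamma,
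\]
and return $(z^+,C^+)=(z(E),C(E))$. In general this is only a local search.

\begin{theorem}\label{th:mcd}
Let $P$ be log-concave. From any starting point, the determinants of the C-step
iterates converge to the MCD minimum. Assume in addition that there is no ellipsoid
of probability $\gamma$ on which $f=\|f\|_\infty$ almost everywhere. Then the MCD set
is unique up to $P$-null sets, and the iterates converge to its mean and covariance.
\end{theorem}

\begin{proof}
\emph{Step 1: Fixed points are optimal.} After an affine change of variables, the
fixed point is $(0,I)$ and $E=\{|x|\le r\}$. Take $G=(1-|x|^2)_+$. Differentiating
under the integral at $(0,r^2I)$ gives
\[
 \nabla_zM=\frac2{r^2}\int_Ex\,dP=0,\qquad
 \frac d{dt}\Big|_{t=0}M(0,r^2e^{2tD})=\frac2{r^2}\int_E x\cdot Dx\,dP
 =\frac{2\gamma}{r^2}\tr D .
\]
By Proposition~\ref{pr:stationary}, $(0,r^2I)$ solves \eqref{ME} at its volume.

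Let $P(B)=\gamma$, and write $z(B)=z'$ and $C(B)=\lambda\Sigma'$ with
$\det\Sigma'=1$. With $q(x)=\Sigma'^{-1}(x-z',x-z')$,
\begin{align*}
 \gamma\lambda d=\int_Bq\,dP
 &\ge\gamma r^2-\int(r^2-q)_+\,dP=\gamma r^2-r^2M(z',r^2\Sigma')\\
 &\ge\gamma r^2-r^2M(0,r^2I)=\int_E|x|^2dP=\gamma d .
\end{align*}
Thus $\lambda\ge1$, and $E$ is optimal.

Under the additional assumption, $(0,r^2I)$ is not flat, and its mass is less than
one. So Theorem~\ref{th:unique} applies. If $\lambda=1$, equality in the second
inequality forces $(z',\Sigma')=(0,I)$. Equality in the first then forces $B=E$ up to
a $P$-null set.

\emph{Step 2: Limit points are fixed points.} Since $P$ has a density with convex
support, $r\mapsto P(E)$ is continuous, and strictly increasing where it lies in
$(0,1)$. Hence the C-step is well defined. It is continuous by dominated convergence.

After one step, each iterate has the form $(z,C)=(z(B),C(B))$. These pairs are
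bounded because $P(\cdot\mid B)\le P/\gamma$. Their determinants are bounded below
because the density of $P(\cdot\mid B)$ is at most $\|f\|_\infty/\gamma$ and Gaussians
maximize entropy. The iterates therefore stay in a compact set.

We now follow \cite{RV}. Among sets of probability $\gamma$, the ellipsoid $E$
minimizes the integral of $C^{-1}(x-z,x-z)$. Comparison with $B$ gives
\begin{equation}\label{eq:cstep}
 \tr(C^{-1}C^+)+C^{-1}(z^+-z,z^+-z)\le d .
\end{equation}
By the arithmetic--geometric mean inequality, \eqref{eq:cstep} implies
$\det C^+\le\det C$, with equality only if $(z^+,C^+)=(z,C)$. So the determinants
converge. A limit point of the iterates satisfies \eqref{eq:cstep} and
$\det C^+=\det C$, and is therefore a fixed point. Step~1 completes the proof.
\end{proof}

\section{Proof of Concavity}\label{se:concave}

Until the last paragraph of this section, $(V,w)$ is regular and we use the notation
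of Section~\ref{se:lift}. Then $\omega$ is bounded above and away from zero, and
\[
 \nabla^2W=\omega I+w''(|x|^2/2)\,xx^\top\succeq\omega I .
\]
Let $Lh=\operatorname{div}\nabla h-\nabla(V+W)\cdot\nabla h$. Its standard properties
are listed in Lemma~\ref{le:bochner}.

\subsection{The Second Variation}

\begin{lemma}\label{le:second}
Suppose that $\E[\omega x]=0$, and let $\ell(t)=\log M(tb,e^{2tD})$. Then
\[
 \ell'(0)=\tr(SD),\qquad -\ell''(0)=\inf_{h\in C_c^\infty}\mathcal Q(\nabla h).
\]
\end{lemma}

\begin{proof}
At $t=0$, the first two derivatives of $e^{-tD}(x-tb)$ are $-Y$ and $D^2x+2Db$. Put
$u=\nabla W\cdot Y$. Differentiating under the integral and using $\E[\nabla W]=0$,
we obtain $\ell'(0)=\E[u]=\tr(SD)$ and
\begin{equation}\label{eq:ell}
 -\ell''(0)=\E[\nabla^2W(Y,Y)]+\tr(D^2S)-\Var(u).
\end{equation}
By Lemma~\ref{le:bochner}, with $R=\nabla h$,
\begin{align*}
 \Var(u)&=\sup_{h\in C_c^\infty}\E\big[-2u\,Lh-(Lh)^2\big]\\
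 &=\sup_{h\in C_c^\infty}\E\big[2\nabla u\cdot R-\|\nabla R\|^2-\nabla^2(V+W)(R,R)\big].
\end{align*}
Insert $\nabla u=\nabla^2W\,Y+\omega Dx$ and substitute into \eqref{eq:ell}. The terms
containing $\nabla^2W$ combine to $\nabla^2W(R-Y,R-Y)$, which gives \eqref{eq:Q}.
\end{proof}

\subsection{A Change of Base Measure}

Define the integrated window $e^{-\bar w}$ by
\[
 e^{-\bar w(t)}=\frac{\int_t^\infty e^{-w}}{\int_0^\infty e^{-w}},
 \qquad\text{so that}\qquad \bar w'(t)=\frac{e^{-w(t)}}{\int_t^\infty e^{-w}} .
\]
Convexity of $w$ gives $\int_t^\infty e^{-w}\le e^{-w(t)}/w'(t)$, that is,
$\bar w'\ge w'$. Equality holds for large $t$, where $w$ is affine. Differentiation
gives
\begin{equation}\label{eq:wbar}
 \bar w''=\bar w'(\bar w'-w')\ge0 .
\end{equation}
Hence $(V,\bar w)$ is again regular. Put $\bar\omega(x)=\bar w'(|x|^2/2)$. The base
measure $\bar\nu$ associated with $(V,\bar w)$ is proportional to $\nu/\bar\omega$.

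The next lemma requires no symmetry and no centering.

\begin{lemma}\label{le:poincare}
For all $h,k\in C_c^\infty(\R^d)$,
\begin{align}
 \E\big[(Lh)^2/\omega\big]&\ge\E|\nabla h|^2+\E\big[\|\nabla^2h\|^2/\bar\omega\big],
 \label{eq:P1}\\
 \min_{c\in\R}\E[\omega(k-c)^2]&\le\E|\nabla k|^2,\label{eq:P2}\\
 \Var(k)&\le\E\big[|\nabla k|^2/\bar\omega\big].\label{eq:P3}
\end{align}
\end{lemma}

\begin{proof}
Put $a=\bar\omega-\omega\ge0$ and $r=x\cdot\nabla h$. The generator associated with
$\bar\nu$ maps $h$ to $Lh-ar$. By \eqref{eq:wbar}, the potential of $\bar\nu$ has
Hessian $\nabla^2V+\bar\omega I+a\bar\omega\,xx^\top$. Apply \eqref{eq:bochner} to
$\bar\nu$ and drop the nonnegative term in $\nabla^2V$:
\[
 \E\big[(Lh-ar)^2/\bar\omega\big]\ge
 \E\big[\|\nabla^2h\|^2/\bar\omega\big]+\E|\nabla h|^2+\E[ar^2].
\]
Since $\bar\omega=\omega+a$, the Cauchy--Schwarz inequality gives the pointwise bound
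\[
 (Lh-ar)^2/\bar\omega\le(Lh)^2/\omega+ar^2 .
\]
The terms $\E[ar^2]$ cancel, and \eqref{eq:P1} follows.

For \eqref{eq:P2}, choose $c$ so that $u=\omega(k-c)$ has mean zero. Choose
$h_j\in C_c^\infty$ with $-Lh_j\to u$ in $L^2(\nu)$. By \eqref{eq:P1},
\[
 \E[u^2/\omega]=\E[uk]=\lim_j\E[\nabla h_j\cdot\nabla k]
 \le\big(\E[u^2/\omega]\big)^{1/2}\big(\E|\nabla k|^2\big)^{1/2},
\]
which is \eqref{eq:P2}. Finally, \eqref{eq:P3} is \eqref{eq:P2} for the regular pair
$(V,\bar w)$, because $\bar\omega\bar\nu$ is proportional to $\nu$.
\end{proof}

\begin{lemma}\label{le:dual}
Suppose that $\E[\omega x]=0$. Then $0\preceq S\preceq I$, and for all $e\in\R^d$ and
$k\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:dual}
 2\,\E[\omega\,(e\cdot x)\,k]-\E|\nabla k|^2\le\tfrac12\,e\cdot(S+S^2)e .
\end{equation}
\end{lemma}

\begin{proof}
The function $u=\omega\,(e\cdot x)$ has mean zero. Choose $h_j\in C_c^\infty$ with
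$-Lh_j\to u$ in $L^2(\nu)$, and put $R_j=\nabla h_j$. Then
\[
 \E[R_j]=\E[-xLh_j]\to Se,\qquad \E[(Lh_j)^2/\omega]\to e\cdot Se .
\]
Combine \eqref{eq:P1} with \eqref{eq:P3} applied to each component of $R_j$:
\[
 \E[(Lh_j)^2/\omega]\ge\E|R_j|^2+\E|R_j-\E R_j|^2=2\,\E|R_j|^2-|\E R_j|^2 .
\]
Consequently,
\[
 |Se|^2\le\limsup_j\E|R_j|^2\le\tfrac12\big(e\cdot Se+|Se|^2\big).
\]
Thus $S^2\preceq S$, which means $0\preceq S\preceq I$. The left side of
\eqref{eq:dual} is the limit of $\E[2R_j\cdot\nabla k-|\nabla k|^2]$, and this
expectation is at most $\E|R_j|^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:concave}}

We first prove (ii). Take $(z,A)=(0,I)$, so that $\E[\omega x]=0$. Choose $\alpha>0$
with $\nabla^2V,\nabla^2W\succeq\alpha I$. If $D=0$, then
\[
 \mathcal Q(R)\ge\alpha\,\E\big[|R|^2+|R-b|^2\big]\ge\alpha|b|^2/2 .
\]
By Lemma~\ref{le:second}, the concave function $\log M(\cdot,I)$ has a negative
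definite Hessian at its maximizer. So the optimal center is unique. It depends
smoothly on $\Sigma$ by the implicit function theorem, and hence $\Phi$ is smooth.

Along $\Sigma_t=e^{2tD}$, the optimal center has the form $tb+O(t^2)$ for some $b$.
Since $\nabla_z\log M(0,I)=0$, the functions $\Phi(\Sigma_t)$ and $\ell(t)$ have the
same first and second derivatives at $0$. The first derivative is $\tr(SD)$.

For the second, let $R=\nabla h$ with $h\in C_c^\infty$, and let $e_1,\dots,e_d$ be
the standard basis. Drop the nonnegative terms in $\nabla^2V$ and $\nabla^2W$ from
\eqref{eq:Q}, and apply \eqref{eq:dual} with $k=R_i$ and $e=De_i$:
\begin{align*}
 \mathcal Q(R)&\ge\tr(D^2S)-\sum_{i=1}^d
 \Big(2\,\E[\omega\,(De_i\cdot x)R_i]-\E|\nabla R_i|^2\Big)\\
 &\ge\tr(D^2S)-\tfrac12\tr\big(D^2(S+S^2)\big)=\tfrac12\tr\big(D^2S(I-S)\big).
\end{align*}
Lemma~\ref{le:second} now gives \eqref{eq:curv}.

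As $0\preceq S\preceq I$, it follows that $\Phi$ is geodesically concave for regular
pairs. Part (i) follows by passing to the limit in Lemma~\ref{le:approx}.\qed

\section{Proof of Uniqueness and Stability}\label{se:unique}

Fix $s\in(0,1)$, put $\sigma=s(1-s)$, and consider the geodesically concave function
\[
 F(\Sigma)=\Phi(\Sigma)-s\,\vv(\Sigma).
\]
Since $M\le\min\{\|f\|_1,c_0e^{\vv}\}$, we have
\begin{equation}\label{eq:Fbound}
 F\le(1-s)\log\|f\|_1+s\log c_0 .
\end{equation}
We first show that the shape maximizing $F$ is unique, and then that its center is.

\subsection{The Shape}

\begin{lemma}\label{le:shape}
The function $F$ has a maximizer $\Sigma_s$. For every $\Sigma$, with
$\Delta=F(\Sigma_s)-F(\Sigma)$,
\begin{equation}\label{eq:shape}
 \dist(\Sigma,\Sigma_s)\le2\Delta/\sigma+\sqrt{8\Delta/\sigma}.
\end{equation}
In particular, the maximizer is unique.
\end{lemma}

\begin{proof}
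\emph{Step 1: Regular pairs.} By Theorem~\ref{th:concave}, the Riemannian gradient of
$F$ has norm $\|S-sI\|$. If this norm is at most $\sigma/2$, every eigenvalue
$\lambda\in[0,1]$ of $S$ satisfies
$\lambda(1-\lambda)\ge\sigma-|\lambda-s|\ge\sigma/2$. Thus \eqref{eq:curv} gives
\begin{equation}\label{eq:strong}
 \operatorname{Hess}F\preceq-\sigma/4\qquad\text{wherever }|\nabla F|\le\sigma/2 .
\end{equation}

Run the gradient ascent flow of $F$ from $\Sigma$, and let $p(t)=|\nabla F|$ be its
speed. We have $(p^2)'=2\operatorname{Hess}F(\nabla F,\nabla F)\le0$, so the flow
exists for all times. By \eqref{eq:Fbound}, $\int_0^\infty p^2<\infty$. Hence there is
a first time $t_1$ with $p(t_1)\le\sigma/2$.

For $t\ge t_1$, \eqref{eq:strong} gives $p'\le-\sigma p/4$. So the flow has finite
length and converges to a critical point $\Sigma_s$. By concavity and
\eqref{eq:strong}, this point is the unique maximizer of $F$. In particular, it does
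not depend on $\Sigma$.

Let $\delta(t)=\int_t^\infty p^2$, so that $\delta(0)=\Delta$. The length of the flow
up to $t_1$ is at most $(2/\sigma)\int_0^{t_1}p^2\le2\Delta/\sigma$. For $t\ge t_1$,
the exponential decay of $p$ gives $\delta(t)\le2p(t)^2/\sigma$. As long as
$\delta>0$, it follows that
\[
 -\big(\sqrt\delta\big)'=\frac{p^2}{2\sqrt\delta}\ge p\sqrt{\sigma/8}.
\]
The remaining length is therefore at most $\sqrt{8\Delta/\sigma}$. This proves
\eqref{eq:shape}.

\emph{Step 2: General pairs.} Let $F_k$ correspond to the regular pairs of
Lemma~\ref{le:approx}, and let $\Sigma^k$ be its maximizer. Then $F_k\to F$ locally
uniformly, and $\sup_k\max F_k<\infty$ by \eqref{eq:Fbound}. Applying
\eqref{eq:shape} to $F_k$ at $\Sigma=I$ shows that $(\Sigma^k)$ is bounded. Along a
subsequence, $\Sigma^k\to\Sigma_s$ and $\max F_k\to F(\Sigma_s)$. Thus $\Sigma_s$
maximizes $F$, and \eqref{eq:shape} passes to the limit.
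\end{proof}

\subsection{The Center}

\begin{lemma}\label{le:center}
The function $M(\cdot,\Sigma_s)$ has a unique maximizer.
\end{lemma}

\begin{proof}
Suppose not. After an affine change of variables, $\Sigma_s=I$ and both $b$ and $-b$
are maximizers, for some $b\ne0$. By log-concavity, so is $0$.

The function $u_t(x)=f(x)G(x-tb)$ is jointly log-concave in $(t,x)$.
Theorem~\ref{th:dubuc} gives $c$ with $u_{-1}(x-c)=u_0(x)=u_1(x+c)$ almost everywhere.
By continuity, this holds at every point of the interior $\Omega$ of $\{u_0>0\}$. For
$x\in\Omega$, the concave function
\[
 t\mapsto\log u_t(x+tc)=\log f(x+tc)-W\big(x+t(c-b)\big)
\]
takes the same finite value at $-1$, $0$ and $1$. It is therefore constant on
$[-1,1]$, and both of its concave summands are affine there.

\emph{Case 1: $e=c-b\ne0$.} For $x\in\Omega$, convexity of $w$ gives
\[
 w\big(|x|^2/2\big)=\tfrac12W(x+e)+\tfrac12W(x-e)\ge w\big((|x|^2+|e|^2)/2\big).
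\]
Since $w$ is convex and nondecreasing, it vanishes on $[0,(|x|^2+|e|^2)/2]$. Hence
$r=\sup_{x\in\Omega}|x|$ is finite, and $G=1$ on the open ball of radius
$r'=(r^2+|e|^2)^{1/2}>r$. The interior of $\{f>0\}$ is convex, contains $\Omega$, and
has no point with $r<|x|<r'$. So $P$ is concentrated on $\{|x|\le r\}$. Then
$M(0,\lambda^2I)=1$ for $\lambda$ slightly below one. As $s>0$, we get
$F(\lambda^2I)>F(I)$, a contradiction.

\emph{Case 2: $c=b$.} Now $f(x+tb)=f(x)$ for all $x\in\Omega$ and $|t|\le1$. If $G>0$
everywhere, then $\Omega$ is the interior of $\{f>0\}$, and iterating this identity
contradicts integrability of $f$. Otherwise $\Omega$ is bounded. For
$A=I+\varepsilon bb^\top$ with small $\varepsilon>0$, we then have $f(Ax)=f(x)$ on
$\Omega$. Thus
\[
 M(0,A^2)=\det A\int G(x)f(Ax)\,dx\ge\det A\cdot M(0,I).
\]
This gives $F(A^2)\ge F(I)+(1-s)\log\det A>F(I)$, again a contradiction.
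\end{proof}

\subsection{Proof of Theorem~\ref{th:unique}}

We have $\log m(v)=\max\{\Phi(\Sigma):\vv(\Sigma)=v\}$. Since $\Phi$ is concave and
$\vv$ is affine along geodesics, $\log m$ is concave.

As $\lambda\to\infty$, we have $M(0,\lambda^2I)\to1$. As $\lambda\to0$, we have
$\lambda^{-d}M(z,\lambda^2I)\to f(z)\|G\|_1$ at each interior point $z$ of $\{f>0\}$.
Together with $m(v)\le\min\{1,c_0e^v\}$, this yields
\begin{equation}\label{eq:limits}
 \lim_{v\to\infty}m(v)=1,\qquad\lim_{v\to-\infty}e^{-v}m(v)=c_0 .
\end{equation}

Assume that $m(v)<\min\{1,c_0e^v\}$, and let $s$ be a supergradient at $v$:
\[
 \log m(v')\le\log m(v)+s(v'-v)\qquad\text{for all }v'\in\R .
\]
If $s\le0$, letting $v'\to\infty$ contradicts the first limit in \eqref{eq:limits}. If
$s\ge1$, letting $v'\to-\infty$ contradicts the second. So $s\in(0,1)$.

The supergradient inequality says that $\max F=\log m(v)-sv$. Therefore every solution
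$(z^*,\Sigma^*)$ of \eqref{ME} has $F(\Sigma^*)=\max F$. Lemma~\ref{le:shape} gives
$\Sigma^*=\Sigma_s$ and \eqref{eq:growth}, and Lemma~\ref{le:center} determines
$z^*$.\qed

\subsection{Proof of Proposition~\ref{pr:stationary}}

Since $\log M(\cdot,\Sigma)$ is concave and stationary at $z$, we have
$\Phi(\Sigma)=\log M(z,\Sigma)$. Let $\Sigma'$ have the same determinant as $\Sigma$,
and let $(\Sigma_t)$ be the geodesic with $\Sigma_0=\Sigma$ and $\Sigma_1=\Sigma'$. It
has $\tr D=0$. For small $\varepsilon>0$, Theorem~\ref{th:concave} gives
\[
 \Phi(\Sigma')-\Phi(\Sigma)\le\frac{\Phi(\Sigma)-\Phi(\Sigma_{-\varepsilon})}\varepsilon
 \le\frac{\log M(z,\Sigma)-\log M(z,\Sigma_{-\varepsilon})}\varepsilon .
\]
The right side tends to zero as $\varepsilon\to0$. Hence
$\Phi(\Sigma')\le\log M(z,\Sigma)$.\qed

\section{Technical Lemmas}\label{se:tech}

The first lemma is standard; compare \cite{CFM}.

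\begin{lemma}\label{le:bochner}
Let $\nu\propto e^{-U}$ be a probability measure with $U$ smooth on $\R^d$, and let
$Lh=\operatorname{div}\nabla h-\nabla U\cdot\nabla h$. For $h\in C_c^\infty$ and
smooth $k$, we have $\E[kLh]=-\E[\nabla k\cdot\nabla h]$ and
\begin{equation}\label{eq:bochner}
 \E(Lh)^2=\E\big[\|\nabla^2h\|^2+\nabla^2U(\nabla h,\nabla h)\big].
\end{equation}
Moreover, $\{Lh:h\in C_c^\infty\}$ is dense in $\{u\in L^2(\nu):\E u=0\}$.
\end{lemma}

\begin{proof}
The first identity is integration by parts. The second follows from it and from
$\nabla Lh=L\nabla h-\nabla^2U\,\nabla h$.

If $u\in L^2(\nu)$ is orthogonal to every $Lh$, then $u$ is smooth and $Lu=0$ by
elliptic regularity. For $\chi\in C_c^\infty$, integration by parts gives
$\E|\nabla(\chi u)|^2=\E[u^2|\nabla\chi|^2]$. Taking cutoffs $\chi\uparrow1$ with
$\|\nabla\chi\|_\infty\to0$ shows that $u$ is constant.
\end{proof}

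\begin{lemma}\label{le:compact}
The function $M$ is continuous. For all $\eta>0$ and $v\in\R$, the set
$\{(z,\Sigma):M(z,\Sigma)\ge\eta,\ \vv(\Sigma)\le v\}$ is compact. In particular, the
maxima defining $m(v)$ and $\Phi(\Sigma)$ are attained.
\end{lemma}

\begin{proof}
Continuity follows by dominated convergence, since $G$ is continuous almost
everywhere. Let $\lambda$ be the smallest eigenvalue of $\Sigma$, with unit eigenvector
$\theta$. Then
\[
 G\big(\Sigma^{-1/2}(x-z)\big)\le\exp\Big(-w\Big(\frac{(\theta\cdot(x-z))^2}{2\lambda}\Big)\Big).
\]
Since $f\le Ce^{-c|x|}$, the one-dimensional marginals of $P$ have uniformly bounded
densities. Hence $M(z,\Sigma)\le C'\sqrt\lambda$. On the set in question, $\lambda$ is
therefore bounded below, and the bound on $\vv$ confines $\Sigma$ to a compact set.
Finally, $M(z,\Sigma)\to0$ as $|z|\to\infty$, uniformly for such $\Sigma$.
\end{proof}

\begin{lemma}\label{le:approx}
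There are regular pairs $(V_k,w_k)$ such that $f_k=e^{-V_k}\to f$ and $G_k\to G$ in
$L^1$, with $\|f_k\|_\infty\le\|f\|_\infty$. The associated functions $\Phi_k$
converge to $\Phi$ locally uniformly.
\end{lemma}

\begin{proof}
Take the Moreau envelope $\inf_y\{V(y)+k|x-y|^2/2\}$, mollify it with an even kernel at
scale $1/k$, and add $|x|^2/k$. The resulting $V_k$ is smooth, and its Hessian lies
between positive multiples of $I$. It converges to $V$ off the boundary of
$\{V<\infty\}$. It also satisfies $V_k\ge\operatorname{ess\,inf}V$ and
$V_k\ge c|x|-C$, uniformly in $k$.

Extend $w$ by zero to the negative axis and take its infimal convolution with
$k|\cdot|$. Continue the result affinely beyond $t=k$, mollify at scale $k^{-2}$, add
$t/k$, and subtract the value at $0$. The resulting $w_k$ is regular and converges to
$w$ at all but at most one point. By convexity, $w_k(t)\ge ct-C$ uniformly for large
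$k$.

Dominated convergence gives both $L^1$ limits. Since $G_k\le1$,
\[
 \sup_z|M_k(z,\Sigma)-M(z,\Sigma)|\le\|f_k-f\|_1+\|f\|_\infty e^{\vv(\Sigma)}\|G_k-G\|_1 .
\]
Thus $e^{\Phi_k}\to e^{\Phi}$ locally uniformly. The limit is continuous and positive,
so $\Phi_k\to\Phi$ locally uniformly.
\end{proof}

\end{document}
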